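\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbf X}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\Po}{\mathcal P}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\mathrm{Op}_h}
\DeclareMathOperator{\supp}{supp}

\title[Critical points of eigenfunctions]{Critical points of Laplace eigenfunctions on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

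\begin{document}
\maketitle

\begin{abstract}
We show that every real Laplace eigenfunction of frequency $\lambda$ on a closed negatively curved surface has at least $c\lambda$ local extrema. For these surfaces, this answers Yau's question on the growth of the number of critical points. Earlier lower bounds, due to Ghosh-Reznikov-Sarnak, Jung-Zelditch and Jang-Jung, require a reflection symmetry.
\end{abstract}

\section{Introduction}

Let $\X$ be a closed, connected, oriented Riemannian surface and $\Delta$ its non-negative Laplacian. By an \emph{eigenfunction of frequency} $\lambda>0$ we mean a real-valued function $\phi$ with
\[
\Delta\phi=\lambda^2\phi,\qquad \|\phi\|_{L^2(\X)}=1 .
\]
If $t>0$ is a regular value of $|\phi|$, the \emph{excursion set} $\{|\phi|\ge t\}$ is a compact surface with boundary, and each of its connected components contains a local extremum of $\phi$. We put
\[
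\N(\phi):=\sup_{t}\ \#\big\{\text{connected components of }\{|\phi|\ge t\}\big\},
\]
where $t$ runs through the positive regular values. Thus $\phi$ has at least $\N(\phi)$ local extrema. They lie in different components of the critical set, because $\phi$ is constant on each such component by Sard's theorem.

Yau \cite[Problem~76]{Yau82} asked whether the number of critical points of eigenfunctions grows with the eigenvalue. On a general surface it need not. Jakobson and Nadirashvili \cite{JN99} constructed a metric on the torus with a sequence of eigenfunctions whose number of critical points is constant. The geodesic flow in their example is integrable. When the flow is chaotic, eigenfunctions are expected to resemble random waves, which have on the order of $\lambda^2$ critical points \cite{CMW16}. Growth has been proved on surfaces with a reflection symmetry, by counting nodal domains (see Section~\ref{sec:earlier}). Without a symmetry, we know of no earlier proof that the number of critical points is even unbounded.

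Our approach comes from the comparison of Wigner and Patterson-Sullivan distributions, introduced by Anantharaman and Zelditch \cite{AZ07} and developed by Hansen, Hilgert and Schr\"oder \cite{HHS12} and by Delarue and Palmirotta \cite{DP24}. On a hyperbolic surface, $\phi$ is the Poisson transform of its Helgason boundary value $T_\phi$, a distribution on the circle at infinity. A quadratic expression in $\phi$ is therefore the pairing of two copies of $T_\phi$ with an oscillatory integral. The phase is stationary along geodesics, so the leading term is a Radon transform.

We apply this idea to a \emph{quartic} expression, which involves four copies of the boundary value. The phase is now stationary where two geodesics cross, and the leading term is a weighted intersection number. The Gauss-Bonnet theorem then converts crossings into critical points. In variable curvature, Cauchy data on a small circle take the place of $T_\phi$.

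The outcome is the following bound, which holds for all eigenfunctions and not only along a subsequence.

\begin{thm}\label{thm:main}
Suppose that $\X$ has negative curvature. Then there is a constant $c>0$ such that every eigenfunction $\phi$ of frequency $\lambda$ satisfies
\[
\N(\phi)\ge c\lambda .
\]
In particular, $\phi$ has at least $c\lambda$ local extrema.
\end{thm}

\begin{rem}\label{rem:consequences}
\begin{enumerate}[leftmargin=*]
\item Theorem~\ref{thm:main} follows from Theorem~\ref{thm:precise} in Section~\ref{sec:proof}, which applies to arbitrary closed surfaces. In negative curvature, that result also gives
\begin{equation}\label{eq:Lp}
\N(\phi)\ge c_p\,\lambda^2\,\|\phi\|_{L^p}^{-4p/(p-4)},\qquad 4<p\le\infty .
\end{equation}
Hence the estimate $\|\phi\|_\infty=O(\lambda^\eps)$, conjectured in \cite{IS95} for arithmetic surfaces, would imply $\N(\phi)\ge c_\eps\lambda^{2-\eps}$. Any sequence that is bounded in $L^p$ for one $p>4$ attains the random wave order $\lambda^2$.
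\item On any closed surface with ergodic geodesic flow, $\N(\phi_j)\to\infty$ along a density one subsequence of each orthonormal basis of eigenfunctions. Indeed, such a subsequence has the Liouville measure as its quantum limit \cite[Ch.~15]{Zwo12}. This forces $\|\phi_j\|_\infty=o(\lambda_j^{1/2})$ by \cite{GT18}, and Theorem~\ref{thm:precise}(i) applies with $p=\infty$.
\item If the eigenfunction in Theorem~\ref{thm:main} is a Morse function, the Poincar\'e-Hopf theorem shows that it also has at least $c\lambda$ saddle points.
\end{enumerate}
\end{rem}

\begin{rem}
We do not prove the expected order $\lambda^2$ unconditionally. Moreover, the level $t$ that our proof produces is positive and depends on $\phi$, so we obtain no bound on the number of nodal domains.
\end{rem}

The proof revolves around the \emph{energy density}
\begin{equation}\label{eq:E}
E:=\phi^2+q,\qquad q:=\lambda^{-2}|\nabla\phi|^2 .
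\end{equation}
For a single plane wave $E$ is constant, whereas it oscillates on the scale of the wavelength wherever two waves cross. We show that on every surface and for every $M>0$
\begin{equation}\label{eq:key}
\int_{\{E\le M\}}|\nabla E|^2\le 2\pi M^2\,\N(\phi)+C\lambda .
\end{equation}
We then use boundary values to prove that, in negative curvature, the left-hand side is at least $c\lambda^2$ as soon as $M$ is a large multiple of $\lambda^{1/2}$.

\subsection{Relation to earlier work}\label{sec:earlier}

\subsubsection{Surfaces with a reflection}
Every nodal domain contains an extremum, so lower bounds for the number of nodal domains carry over to critical points. Ghosh, Reznikov and Sarnak \cite{GRS13} obtained a power lower bound for even Hecke-Maass forms on the modular surface, assuming the Lindel\"of hypothesis. Jung and Zelditch \cite{JZ16} proved that the number tends to infinity for a density one sequence of even or odd eigenfunctions on a negatively curved surface with a reflection. Jang and Jung \cite{JJ18} treated all Hecke-Maass forms on arithmetic triangle groups. Each of these proofs counts sign changes along the fixed curve of the reflection. Ours uses no distinguished curve.

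\subsubsection{Origin of the other ingredients}
The only deep dynamical input is the full support theorem of Dyatlov and Jin \cite{DJ18} and Dyatlov, Jin and Nonnenmacher \cite{DJN22}. The function $E$ is the classical $P$-function of elliptic theory \cite{Spe81}. Polterovich and Sodin \cite{PS07} used the rotation of the gradient to bound the topology of level sets from above, while \eqref{eq:key} is a bound from below. The computation in Section~\ref{sec:dirichlet} is close to the sum rules of the conformal bootstrap \cite{Bon22,KMP24}. The bilinear estimates follow \cite{Hor73,BGT05}, and the duality argument for large values adapts the one in \cite{Sog17}. Finally, the limit in Proposition~\ref{prop:crossing} is a weighted local form of Bonahon's intersection number of geodesic currents \cite{Bon88}.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects the semiclassical tools and constructs the boundary values. Section~\ref{sec:energy} contains the proof of \eqref{eq:key} and an upper bound for $\|\nabla E\|_{L^2}$. In Section~\ref{sec:crossing} we evaluate the quartic expression, discard the set where $E$ is large, and prove the main results.

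\section{Preliminaries and background}\label{sec:prelim}

We write $h=1/\lambda$, $\|\cdot\|_p$ for the $L^p$-norm and $(\cdot,\cdot)$ for the $L^2$-product. The Gauss curvature is $K$, the distance is $d$, and $J$ is the rotation by $\pi/2$ in $T\X$, which we identify with $T^*\X$. A dot denotes the Riemannian inner product. Constants never depend on $\phi$. An \emph{amplitude} is a smooth function, possibly depending on $h$, each of whose derivatives is bounded uniformly in $h$.

\subsection{Quantum limits}
We use the semiclassical quantization $\Op$ of \cite{Zwo12}. If $a\in C_c^\infty(T^*\X)$ is supported over the interior of a small disk $B$, we take $\Op(a)$ with kernel supported in $B\times B$. It is bounded on $L^p$ for $1\le p\le\infty$, uniformly in $h$.

A sequence of eigenfunctions $\phi_j$ with $\lambda_j\to\infty$ has the \emph{quantum limit} $\mu$ if its Wigner distributions converge to $\mu$, that is,
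\[
(\Op(a)\phi_j,\phi_j)\to\int a\,d\mu\qquad\forall\,a\in C_c^\infty(T^*\X).
\]
Every sequence has a subsequence with a quantum limit, and $\mu$ is a probability measure on the unit sphere bundle $S\X$.

\begin{prop}[\cite{DJ18,DJN22}]\label{prop:DJN}
If $\X$ has negative curvature, every quantum limit has support $S\X$.
\end{prop}

In the same way, a bounded sequence $u_j$ in $L^2(\Sone)$, where $\Sone=\R/2\pi\mathbb Z$, has a semiclassical measure $\m$ on $T^*\Sone$ along a subsequence. The semiclassical measure of $u_j\otimes u_j$ is then $\m\otimes\m$, as one sees by testing with products of symbols.

\subsection{Oscillatory integrals and wave kernels}
Let $\Psi(x,y)$ be a smooth real function near a point of $\R^n\times\R^n$ at which $\det\partial_x\partial_y\Psi\ne0$. For an amplitude $A$ put
\[
\F_Af(x):=h^{-n/2}\int e^{i\Psi(x,y)/h}A(x,y)f(y)\,dy .
\]

\begin{lem}[compare \cite{Hor73}]\label{lem:FIO}
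For amplitudes $A,A'$ supported in a small enough neighborhood of that point, one has $\F_{A'}^*\F_A=\Op(\sigma)+O_{L^2\to L^2}(h)$, where
\[
\sigma\big(y,-\partial_y\Psi(x,y)\big)=(2\pi)^n\,\frac{A\,\overline{A'}}{|\det\partial_x\partial_y\Psi|}(x,y).
\]
In particular, $\F_A$ is bounded on $L^2$, with a bound that involves only finitely many derivatives of $A$. The estimates are uniform for $\Psi$ in a compact family.
\end{lem}

\begin{proof}
The kernel of $\F_{A'}^*\F_A$ at $(y',y)$ is an integral over $x$ with phase $(y'-y)\cdot\eta$, where $\eta=-\int_0^1\partial_y\Psi(x,y'+t(y-y'))\,dt$. On a small neighborhood the map $x\mapsto\eta$ is a diffeomorphism. Changing variables exhibits a pseudodifferential operator with compactly supported amplitude, whose restriction to $y=y'$ is $\sigma$.
\end{proof}

We also need three standard facts about the wave group.
\begin{enumerate}[label=(W\arabic*)]
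\item For small $t>0$, the kernel of $W(t)=\sin(t\sqrt\Delta)/\sqrt\Delta$ has the Hadamard expansion in the functions $(t^2-d(z,y)^2)_+^{k-1/2}$, $k\ge0$, with smooth coefficients, the first of which is positive \cite[Ch.~2]{Sog14}.
\item If $\psi$ has spectrum in $[\tau,\tau+1]$ with respect to $\sqrt\Delta$, where $\tau\ge1$, then
\[
\psi(z)=\tau^{1/2}\int_\X e^{-i\tau d(z,y)}\gamma_\tau(z,y)\tilde\psi(y)\,dy+O(\tau^{-1}\|\psi\|_2)
\]
uniformly in $z$, with $\|\tilde\psi\|_2\le C\|\psi\|_2$. The functions $\gamma_\tau$ are bounded in $C^\infty$. They vanish unless $d(z,y)$ lies in a fixed compact interval of positive numbers below the injectivity radius \cite[Lem.~5.1.3]{Sog93}.
\item If $\X$ has no conjugate points and $\beta\in C_c^\infty(\R\setminus\{0\})$, then the kernel of $\int\beta(t)e^{it(\sqrt\Delta-\lambda)}dt$ is bounded by $C_\beta\lambda^{1/2}$ for $\lambda\ge1$ \cite{Ber77}, \cite[Sec.~3.6]{Sog14}.
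\end{enumerate}

\subsection{Poisson transforms}
Fix a point $o\in\X$ and identify $T_o\X$ with $\mathbb C$. Let $B$ be a closed disk centered at $o$. We will shrink $B$ finitely many times, always independently of $\phi$.

\begin{definition}
A \emph{phase} is a smooth real function $S(z,b)$ on a neighborhood of $B\times\Sone$ such that $\nu(z,b):=\nabla_zS(z,b)$ is a unit vector and $\nu(o,b)=e^{ib}$. The \emph{Poisson transform} with phase $S$ and amplitude $\alpha$ is
\[
\Po_\alpha w(z):=h^{-1/2}\int_{\Sone}e^{iS(z,b)/h}\alpha(z,b)\,w(b)\,db .
\]
Its \emph{directions} are the vectors $\nu(z,b)$ with $(z,b)\in\supp\alpha$.
\end{definition}

\begin{ex}\label{ex:phases}
If $\X$ is hyperbolic, let $o$ be the center of the Poincar\'e disk. The horocycle bracket $\langle z,b\rangle=\log\frac{1-|z|^2}{|z-e^{ib}|^2}$ is a phase. On any surface,
\[
S_\varrho(z,b):=-d\big(z,\exp_o(\varrho e^{ib})\big)
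\]
is a phase when $\varrho>0$ is less than the injectivity radius. We only use these phases, with $\varrho$ in a fixed compact interval.
\end{ex}

For $B$ small, $b\mapsto\nu(z,b)$ parametrizes the unit circle at each $z\in B$, and
\begin{equation}\label{eq:kappa}
\partial_b\nu=\kappa\,J\nu\qquad\text{with }\kappa(z,b)>0 .
\end{equation}
The integral curves of $\nu(\cdot,b)$ are geodesics. By \eqref{eq:kappa}, the function $\partial_bS(\cdot,b)$ is constant along them and strictly monotone across them. Hence
\[
\ell(z,b):=\big(b,-\partial_bS(z,b)\big)\in T^*\Sone
\]
labels the oriented geodesic through $z$ with direction $\nu(z,b)$.

Directly from the definition,
\begin{equation}\label{eq:basic}
\|\Po_\alpha w\|_\infty\le Ch^{-1/2}\|w\|_2,\qquad h\nabla\Po_\alpha w=\Po_{i\nu\alpha+h\nabla\alpha}\,w .
\end{equation}
Stationary phase gives the composition rules
\begin{equation}\label{eq:compose}
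\Op(a)\Po_\alpha=\Po_{\tilde\alpha}+O_{L^2\to L^\infty}(h^2),\qquad
\Po_\alpha\Op(\sigma)=\Po_{(\sigma\circ\ell)\alpha+O(h)} .
\end{equation}
Here $a\in C_c^\infty(T^*\X)$ is supported over the interior of $B$ and $\sigma\in C_c^\infty(T^*\Sone)$. The amplitude $\tilde\alpha=a(z,\nu)\alpha+O(h)$ has its directions in $\supp a$. All bounds involve finitely many derivatives of $\alpha$.

We call two Poisson transforms, possibly with different phases, \emph{transversal} if the angle between their directions at common points of $B$ stays in a fixed compact subset of $(0,\pi)$.

\begin{lem}\label{lem:bilinear}
For every disk $B'$ of radius $\varrho$ one has $\|\Po_\alpha w\|^2_{L^2(B\cap B')}\le C\varrho\|w\|_2^2$. If $\Po_\alpha$ and $\Po_{\alpha'}$ are transversal, then
\begin{equation}\label{eq:bilinear}
\|\Po_\alpha w\cdot\Po_{\alpha'}w'\|_{L^2(B)}\le C\|w\|_2\|w'\|_2 .
\end{equation}
\end{lem}

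\begin{proof}
By a partition of unity we may assume that the amplitudes have small supports. Choose coordinates $z=(x_1,x_2)$ with $\partial_{x_2}$ transversal to $\nu$. Then $\partial_{x_2}\partial_bS\neq0$ by \eqref{eq:kappa}. Apply Lemma~\ref{lem:FIO} with $n=1$ for each fixed $x_1$, and integrate over an interval of length $O(\varrho)$. This proves the first claim.

The product in \eqref{eq:bilinear} equals $\F_{\alpha\alpha'}(w\otimes w')$ for $n=2$ and the phase $\Psi=S(z,b)+S'(z,b')$. Let $\vartheta\in(0,\pi)$ be the angle between $\nu$ and $\nu'$. By \eqref{eq:kappa}, relative to the Riemannian area,
\begin{equation}\label{eq:det}
|\det\partial_z\partial_{(b,b')}\Psi|=\kappa\kappa'\sin\vartheta .
\end{equation}
So Lemma~\ref{lem:FIO} applies again.
\end{proof}

\subsection{Boundary values}

\begin{prop}\label{prop:boundary}
For every eigenfunction $\phi$ of large frequency there are a phase as in Example~\ref{ex:phases}, an amplitude $\alpha$ with $|\alpha|\ge c$, and a function $u$ on $\Sone$ with $\|u\|_2\le C$, such that
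\begin{equation}\label{eq:boundary}
\sup_B\big|(h\nabla)^k(\phi-\Po_\alpha u)\big|\le Ch^{1/2},\qquad k=0,1,2 .
\end{equation}
If $\X$ is hyperbolic, one can take the horocycle bracket as the phase and a truncation of $h^{1/2}T_\phi$ as $u$.
\end{prop}

\begin{proof}
\emph{Constant curvature.} Let $\X=\Gamma\backslash\mathbb H^2$ and $G=\mathrm{PSL}(2,\R)$. Write $\lambda^2=\frac14+r^2$ and $s=\frac12+ir$. By Helgason's theorem \cite[Introduction, \S4]{Hel84}, we have $\phi(z)=T_\phi(e^{s\langle z,\cdot\rangle})$. The principal series $\pi(g)w(b)=e^{s\langle go,b\rangle}w(g^{-1}b)$ is unitary and irreducible. The map $w\mapsto T_\phi(\pi(\cdot)w)$ intertwines it with $L^2(\Gamma\backslash G)$ and sends $1$ to $\phi$, so it is a fixed multiple of an isometry. As in \cite{BR02}, it follows that
\[
\int_{\Gamma\backslash G}\sum_{m\in\mathbb Z}\frac{|T_\phi(\pi(g)e^{im\cdot})|^2}{1+h^2m^2}\,dg\le C\lambda .
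\]
The integrand is the squared semiclassical $H^{-1}$-norm of $T_\phi\circ\pi(g)$. For $g$ in a compact fundamental domain, it is comparable to that of $T_\phi$. Hence the sum $u$ of the Fourier modes $|m|\le C\lambda$ of $h^{1/2}T_\phi$ is bounded in $L^2$. The remaining modes contribute $O(h^\infty)$ on $B$ by non-stationary phase. This gives \eqref{eq:boundary} with $\alpha=e^{(1/2+i(r-\lambda))\langle z,b\rangle}$.

\emph{General case.} Fix a small $\varrho_0>0$ and a smooth cutoff $\beta$ with $\beta=1$ on $[0,4\varrho_0]$ and $\beta=0$ on $[5\varrho_0,\infty)$. Put $\mathcal G=\int_0^\infty\beta(t)e^{-i\lambda t}W(t)\,dt$. Integrating by parts twice gives
\[
(\Delta-\lambda^2)\mathcal G=I-\int_0^\infty(\beta''-2i\lambda\beta')e^{-i\lambda t}W(t)\,dt .
\]
By (W1), the last integral has kernel $O(h^\infty)$ for $d\le3\varrho_0$. Also by (W1), for $\varrho_0/2\le d\le3\varrho_0$ the kernel of $\mathcal G$ is $h^{1/2}e^{-id/h}$ times an amplitude bounded away from zero.

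Since $\int_\X E=2$, there is a $\varrho\in[\varrho_0,2\varrho_0]$ such that the integral of $E$ over the circle $\mathcal C$ of radius $\varrho$ about $o$ is bounded by a constant. Let $n$ be the outward normal of $\mathcal C$. For $z\in B$, Green's formula gives, up to $O(h^\infty)$ in $C^\infty$,
\[
\phi(z)=\int_{\mathcal C}\big(\mathcal G\,\partial_n\phi-\phi\,\partial_n\mathcal G\big)
=\Po_\alpha(h\partial_n\phi)+\Po_{\alpha'}(\phi|_{\mathcal C}).
\]
Here the phase is $S_\varrho$, and $|\alpha|\ge c$ and $\alpha'=i(\partial_nd)\alpha+O(h)$.

The tangential derivative of $d(z,\cdot)$ along $\mathcal C$ is a function of $\ell(z,b)$, and it is small for $z\in B$. Since $|\nabla d|=1$, we get $i\partial_nd=\sigma\circ\ell$ for some $\sigma\in C_c^\infty(T^*\Sone)$. By \eqref{eq:basic} and \eqref{eq:compose}, the function $u=h\partial_n\phi+\Op(\sigma)(\phi|_{\mathcal C})$ satisfies \eqref{eq:boundary}.
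\end{proof}

Covering $\X$ by finitely many disks $B$ and using \eqref{eq:basic} and Lemma~\ref{lem:bilinear}, we recover the well-known bounds
\begin{equation}\label{eq:apriori}
\|E\|_\infty\le C\lambda,\qquad \int_{d(x,\cdot)\le\varrho}\phi^2\le C\varrho\quad\forall\,x\in\X,\ \varrho>0 .
\end{equation}
In particular, $\int_\X E^2\le C\lambda$.

\section{Excursion sets and the energy density}\label{sec:energy}

In this section $\X$ is an arbitrary closed oriented surface. On the set $\{q>0\}$ consider the orthonormal frame $e_1=\nabla\phi/|\nabla\phi|$, $e_2=Je_1$. Its connection form is
\[
\omega(Y):=\nabla_Ye_1\cdot e_2=\frac{\nabla^2\phi(Y,e_2)}{|\nabla\phi|},
\]
and $d\omega$ is $-K$ times the area form. Write $\phi_{ik}=\nabla^2\phi(e_i,e_k)$. The eigenvalue equation says that $\phi_{11}+\phi_{22}=-\lambda^2\phi$. Therefore
\[
dE(e_1)=2h^2|\nabla\phi|(\lambda^2\phi+\phi_{11})=-2h^2|\nabla\phi|\,\phi_{22},\qquad
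dE(e_2)=2h^2|\nabla\phi|\,\phi_{12}.
\]
In other words,
\begin{equation}\label{eq:conjugate}
dE(Y)=-2q\,\omega(JY)\qquad\text{for all tangent vectors }Y.
\end{equation}
Thus the gradient of $\phi$ turns monotonically along each level curve of $E$.

\subsection{The Euler characteristic of excursion sets}

\begin{prop}\label{prop:euler}
If $t>0$ is a regular value of $E$, then it is a regular value of $\phi^2$, and the Euler characteristic $\chi(t)$ of $\{\phi^2\ge t\}$ satisfies
\begin{equation}\label{eq:euler}
2\pi\chi(t)=\int_{\{E=t\}}\frac{|\nabla E|}{2q}\,ds+\int_{\{E\ge t\}}K .
\end{equation}
Moreover, \eqref{eq:key} holds for all $M>0$.
\end{prop}

\begin{proof}
At a critical point of $\phi$ one has $E=\phi^2$ and $dE=0$. Hence $\nabla\phi$ has no zero on $\{\phi^2\le t\le E\}$. In particular, $t$ is a regular value of $\phi^2$, and $D':=\{\phi^2\ge t\}$ lies in the interior of $D:=\{E\ge t\}$. By Stokes' theorem,
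\[
\int_{\partial D}\omega-\int_{\partial D'}\omega=-\int_{D\setminus D'}K .
\]
Along $\partial D'$ the field $e_1$ is a unit normal, so $\omega$ restricts to the geodesic curvature form. The Gauss-Bonnet theorem gives $\int_{\partial D'}\omega=2\pi\chi(t)-\int_{D'}K$. Along $\partial D$ the outward normal is $n=-\nabla E/|\nabla E|$, and \eqref{eq:conjugate} gives $\omega(Jn)=|\nabla E|/2q$. This proves \eqref{eq:euler}.

Since $\phi$ vanishes somewhere, every component of $D'$ has non-empty boundary, and so has Euler characteristic at most $1$. Hence $\chi(t)\le\N(\phi)$. On $\{E=t\}$ we have $q\le t$. The coarea formula and Sard's theorem now yield
\begin{align*}
\int_{\{E\le M\}}|\nabla E|^2&=\int_0^M\int_{\{E=t\}}|\nabla E|\,ds\,dt
\le\int_0^M2t\Big(2\pi\chi(t)-\int_{\{E\ge t\}}K\Big)dt\\
&\le2\pi M^2\N(\phi)+\|K\|_\infty\int_\X E^2 .
\end{align*}
The last term is $O(\lambda)$ by \eqref{eq:apriori}.
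\end{proof}

\subsection{The Dirichlet integral of the energy density}\label{sec:dirichlet}
The $L^2$-norm of $E$ is not known to be bounded, and on some surfaces it is unbounded. Its gradient behaves better.

\begin{prop}\label{prop:dirichlet}
One has $\|h\nabla E\|_2\le C$.
\end{prop}

\begin{proof}
By \eqref{eq:conjugate}, the form $q^2\omega$ extends smoothly to $\X$, and its differential is $-\nabla q\cdot\nabla E-Kq^2$ times the area form. Therefore $\int\nabla q\cdot\nabla E=-\int Kq^2$. Since $\Delta(\phi^2)=2\lambda^2(\phi^2-q)$, we obtain
\begin{equation}\label{eq:sumrule}
\int_\X|\nabla E|^2=\int_\X E\,\Delta(\phi^2)-\int_\X Kq^2=2\lambda^2\int_\X(\phi^4-q^2)+O(\lambda).
\end{equation}

It remains to bound $\int(\phi^4-q^2)$ from above. Choose $k>0$ with $K\ge-k$ and put $V=(\Delta+2k)^{-1}\phi^2$. The kernel of $(\Delta+2k)^{-1}$ is $O(1+|\log d|)$, so \eqref{eq:apriori} implies $\|V\|_\infty\le C$.

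Let $Q$ be the trace-free part of $h^2\,d\phi\otimes d\phi$, and let $H$ be the trace-free part of $\nabla^2V$. One computes $|Q|^2=\frac12q^2$ and $\operatorname{div}Q=-\frac12d(\phi^2)$. Hence $(Q,H)=\frac12(\phi^2,\Delta V)$. Bochner's formula gives
\[
\|H\|_2^2=\tfrac12\|\Delta V\|_2^2-\int_\X K|\nabla V|^2\le\tfrac12\big((\Delta+2k)V,\Delta V\big)=\tfrac12(\phi^2,\Delta V).
\]
Expanding $\|Q-H\|_2^2\ge0$, we find
\[
\int_\X q^2\ge(\phi^2,\Delta V)=\int_\X\phi^4-2k(\phi^2,V)\ge\int_\X\phi^4-C .
\]
Together with \eqref{eq:sumrule}, this proves the claim.
\end{proof}

\section{Crossing geodesics and critical points}\label{sec:crossing}

Consider a sequence of eigenfunctions with quantum limit $\mu$. Assume that $\supp\mu$ contains two linearly independent vectors $e^{ib_0},e^{ib_1}\in S_o\X$ over a point $o$. We drop the index of the sequence from the notation.

Let $S$, $\alpha$ and $u$ be given by Proposition~\ref{prop:boundary}. After passing to a subsequence, $S$ and $\alpha$ converge in $C^\infty$, and the boundary values $u$ have a semiclassical measure $\m$. In the formulas for limits, $\nu$, $\kappa$, $\ell$ and $\alpha$ stand for the limiting objects. We regard $\m$ as a measure on oriented geodesics. We regard
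\[
\varpi:=|\alpha|^2/\kappa
\]
as a positive function on the unit sphere bundle over $B$. For Helgason boundary values, $\varpi=1$.

By \eqref{eq:compose} and \eqref{eq:boundary}, for symbols $a$ supported over the interior of $B$,
\begin{equation}\label{eq:Opphi}
\Op(a)\phi=\Po_{\tilde\alpha}u+O_{L^\infty}(h^{1/2}),\qquad\tilde\alpha=a(z,\nu)\alpha+O(h).
\end{equation}

\subsection{Wigner distributions and the Radon transform}
We begin with the quadratic case. It is a local counterpart of the relation between Wigner and Patterson-Sullivan distributions in \cite{AZ07,DP24}.

\begin{lem}\label{lem:radon}
If $a$ is supported in a small neighborhood of a vector in $S_o\X$, then
\[
\int|a|^2\,d\mu=2\pi\int\Big(\int_\ell|a|^2\varpi\,dt\Big)d\m(\ell),
\]
where $dt$ is arc length. In particular, $\ell(o,b_0)$ and $\ell(o,b_1)$ belong to $\supp\m$.
\end{lem}

\begin{proof}
The left-hand side is the limit of $\|\Op(a)\phi\|_2^2$, and hence of $\|\Po_{\tilde\alpha}u\|_2^2$. Use coordinates $(x_1,x_2)$ as in the proof of Lemma~\ref{lem:bilinear}, and let $\theta\,dx_1dx_2$ be the area element. By Lemma~\ref{lem:FIO}, for fixed $x_1$ the integral over $x_2$ is uniformly bounded. It converges to the $\m$-integral of
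\[
\frac{2\pi|a|^2|\alpha|^2\theta}{\kappa\,|J\nu\cdot\partial_{x_2}|}=2\pi|a|^2\varpi\,\Big|\frac{dt}{dx_1}\Big| ,
\]
evaluated at the point of $\ell$ with first coordinate $x_1$. Integration over $x_1$ proves the formula. If $\ell(o,b_k)$ were outside $\supp\m$, the right-hand side would vanish for all $a$ supported close enough to $e^{ib_k}$. This would contradict $e^{ib_k}\in\supp\mu$.
\end{proof}

\subsection{Products of transversal waves}
For $k=0,1$, fix a symbol $a_k\ge0$ that is positive at $e^{ib_k}\in S_o\X$ and has sufficiently small support. Put
\[
v_k:=\Op(a_k)\phi .
\]
Fix also a smooth real vector field $Y$ with $Y(o)=e^{ib_0}+e^{ib_1}$.

\begin{prop}\label{prop:crossing}
One has $\|v_0v_1\|_2\le C$ and $(hYE,v_0v_1)\to ic_0$, where
\[
c_0=8\pi^2\iint Y\cdot(\nu+\nu')\,\tan\frac\vartheta2\;(a_0\varpi)(z,\nu)\,(a_1\varpi)(z,\nu')\,d\m(\ell)\,d\m(\ell')>0 .
\]
The integral runs over the pairs of geodesics that cross at a point $z\in B$. The vectors $\nu,\nu'$ are their directions at $z$, and $\vartheta$ is the angle between them.
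\end{prop}

\begin{proof}
Let $\F$ refer to the phase $\Psi=S(z,b)+S(z,b')$, and write $\nu=\nu(z,b)$, $\nu'=\nu(z,b')$. All Poisson transforms of $u$ are bounded in $L^2(B)$ by Lemma~\ref{lem:bilinear}. Thus \eqref{eq:basic}, \eqref{eq:boundary} and \eqref{eq:Opphi} give, in $L^2(B)$,
\[
hYE=\F_A(u\otimes u)+O(h^{1/2}),\qquad v_0v_1=\F_{A'}(u\otimes u)+O(h^{1/2}).
\]
Here $A$ is symmetric in $b$ and $b'$, and
\begin{align*}
A&=i\,Y\cdot(\nu+\nu')\,(1-\nu\cdot\nu')\,\alpha(z,b)\alpha(z,b')+O(h),\\
A'&=a_0(z,\nu)\,a_1(z,\nu')\,\alpha(z,b)\alpha(z,b')+O(h).
\end{align*}
The amplitude $A'$ is supported near $(o,b_0,b_1)$, so $v_0v_1$ is bounded in $L^2$ by \eqref{eq:bilinear}. By Proposition~\ref{prop:dirichlet}, the two remainders do not affect the limit of the pairing.

Let $\zeta(b,b')$ be a cutoff supported near $(b_0,b_1)$. We require that $\zeta=1$ near all pairs $(b,b')$ that occur in $\supp A'$. Decompose
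\[
A=\zeta(b,b')A+\zeta(b',b)A+A'' .
\]
A non-zero vector is a sum of two unit vectors in at most one way, up to order. Hence, at a common point $z$, the values of $\nabla_z\Psi=\nu+\nu'$ on $\supp A''$ stay away from those on $\supp A'$. Integration by parts in $z$ gives $\F_{A'}^*\F_{A''}=O(h^\infty)$.

The first two terms of the decomposition contribute equally, because $u\otimes u$ is symmetric. We conclude that
\[
(hYE,v_0v_1)=2\big(\F_{A'}^*\F_{\zeta A}(u\otimes u),\,u\otimes u\big)+o(1).
\]
By Lemma~\ref{lem:FIO}, the operator on the right is pseudodifferential. Its symbol at $(\ell(z,b),\ell(z,b'))$ is $(2\pi)^2A\overline{A'}$ divided by the determinant \eqref{eq:det}. The semiclassical measure of $u\otimes u$ is $\m\otimes\m$, and $(1-\cos\vartheta)/\sin\vartheta=\tan(\vartheta/2)$. This gives the stated limit.

The integrand is continuous. It is non-negative because the supports of $a_0$ and $a_1$ are small. It is positive at $(\ell(o,b_0),\ell(o,b_1))$, a point of $\supp(\m\otimes\m)$ by Lemma~\ref{lem:radon}. Hence $c_0>0$.
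\end{proof}

\subsection{Large values}
To combine Proposition~\ref{prop:crossing} with \eqref{eq:key}, we must show that $v_0v_1$ is not concentrated where $E$ is large.

\begin{lem}\label{lem:dual}
Suppose that $\X$ has no conjugate points. Let $L\ge1$, $F\in L^2(\X)$ and $f=F\,\overline{v_1}$. Then
\[
|(v_0,f)|^2\le CL^{-1}\|F\|_2^2+C_L\lambda^{1/2}\|f\|_1^2 ,
\]
with $C$ independent of $L$. The same holds with $v_0$ and $v_1$ exchanged.
\end{lem}

\begin{proof}
Let $\Pi_m$ be the spectral projector of $\sqrt\Delta$ onto $[m,m+1)$, for integers $m\geq0$. We claim that there is an exponent $N_0$ such that
\begin{equation}\label{eq:cluster}
\|v_1\cdot\Op(a_0)\Pi_m\psi\|_2\le C(1+|m-\lambda|)^{N_0}\|\psi\|_2\qquad\forall\,\psi\in L^2(\X).
\end{equation}
For $|m-\lambda|\ge\lambda/2$ this follows from $\|v_1\|_\infty\le C\lambda^{1/2}$. For the other $m$, write the integral in (W2) in the polar coordinates $y=\exp_o(\varrho e^{ib})$. On $B$, up to $O_{L^\infty}(h\|\psi\|_2)$, this gives
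\[
\Pi_m\psi=\int\Po_{\alpha_\varrho}w_\varrho\,d\varrho,\qquad\int\|w_\varrho\|_2\,d\varrho\le C\|\psi\|_2 .
\]
The phases are the $S_\varrho$. The amplitudes absorb the factor $e^{-i(m-\lambda)d}$, so their derivatives grow polynomially in $|m-\lambda|$. After applying $\Op(a_0)$, each of these Poisson transforms is transversal to the one that represents $v_1$. Now \eqref{eq:cluster} follows from \eqref{eq:compose}, \eqref{eq:Opphi}, Lemma~\ref{lem:bilinear} and Minkowski's inequality.

Put $f'=\Op(a_0)^*f$, so that $(v_0,f)=(\phi,f')$ and $\|f'\|_1\le C\|f\|_1$. Since $(f',\Pi_m\psi)=(F,v_1\cdot\Op(a_0)\Pi_m\psi)$, the estimate \eqref{eq:cluster} implies
\begin{equation}\label{eq:Pim}
\|\Pi_mf'\|_2\le C(1+|m-\lambda|)^{N_0}\|F\|_2 .
\end{equation}
Choose a Schwartz function $\rho\ge0$ with $\rho(0)=1$ and $\hat\rho$ compactly supported. Then
\[
|(\phi,f')|^2\le\big(\rho(L(\sqrt\Delta-\lambda))f',f'\big)
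=\frac1{2\pi L}\int\hat\rho(t/L)\,\big(e^{it(\sqrt\Delta-\lambda)}f',f'\big)\,dt .
\]
Insert $1=\beta(t)+(1-\beta(t))$, where $\beta\in C_c^\infty(\R)$ equals $1$ near $0$. The first part is the quadratic form of a spectral multiplier bounded by $C_NL^{-1}(1+|\sqrt\Delta-\lambda|)^{-N}$ for every $N$. By \eqref{eq:Pim} it is at most $CL^{-1}\|F\|_2^2$. By (W3) the second part is at most $C_L\lambda^{1/2}\|f'\|_1^2$.
\end{proof}

\begin{prop}\label{prop:large}
Let $\eps>0$. There is an $R>0$ such that, for large $\lambda$,
\[
\int_{\{E>M\}}|v_0v_1|^2\le\eps
\]
in each of the following two cases:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $M=R\,\|\phi\|_p^{2p/(p-4)}$ for a fixed $p\in(4,\infty]$;
\item $M=R\,\lambda^{1/2}$, and $\X$ has no conjugate points.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Interior elliptic estimates on disks of radius $h$ give $\|E\|_{p/2}\le C\|\phi\|_p^2$. For $p=\infty$ the set $\{E>M\}$ is therefore empty when $R$ is large. For $p<\infty$, the inequalities of H\"older and Chebyshev bound the integral by
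\[
C\|\phi\|_p^4\,\big(\|\phi\|_p^p\,M^{-p/2}\big)^{1-4/p}=CR^{-(p-4)/2}.
\]

(ii) Let $D_k=\{|v_k|>R_0\lambda^{1/4}\}$, with $R_0$ to be chosen. We apply Lemma~\ref{lem:dual} to $F=\mathbf 1_{D_0}v_0v_1$. For this choice,
\[
(v_0,f)=\|F\|_2^2,\qquad\|f\|_1=\int_{D_0}|v_0||v_1|^2\le R_0^{-1}\lambda^{-1/4}\|F\|_2^2 .
\]
Hence
\[
\|F\|_2^4\le CL^{-1}\|F\|_2^2+C_LR_0^{-2}\|F\|_2^4 .
\]
Choose first $L\ge6C/\eps$ and then $R_0^2\ge2C_L$. This gives $\|F\|_2^2\le\eps/3$. The same argument applies to $D_1$, so $D_0\cup D_1$ contributes at most $2\eps/3$.

Next we use a partition of unity in $b$, subordinate to short arcs. By \eqref{eq:basic} and \eqref{eq:boundary}, on $B$ we have
\[
E\le C\sum_l|w_l|^2+Ch ,
\]
where the $w_l$ are a fixed finite number of Poisson transforms of $u$ with directions in short arcs. A short arc cannot be close to both $\pm e^{ib_0}$ and $\pm e^{ib_1}$. So for each $l$ there is a $k(l)\in\{0,1\}$ with $\|w_lv_{k(l)}\|_2\le C$, by \eqref{eq:Opphi} and Lemma~\ref{lem:bilinear}.

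On $B\cap\{E>M\}$ we have $M\le C\sum_l|w_l|^2$. Outside $D_0\cup D_1$ we have $|v_0|^2,|v_1|^2\le R_0^2\lambda^{1/2}$. Where both conditions hold,
\[
|v_0v_1|^2\le\frac CM\sum_l|w_l|^2|v_0|^2|v_1|^2\le\frac{CR_0^2}R\sum_l|w_lv_{k(l)}|^2 .
\]
The integral of the right-hand side is at most $\eps/3$ when $R$ is large. Since $v_0v_1$ vanishes outside $B$, the proof is complete.
\end{proof}

\subsection{Proof of main results}\label{sec:proof}
The preceding estimates give the following statement, in which the curvature may have any sign.

\begin{thm}\label{thm:precise}
Let $\X$ be a closed, connected, oriented Riemannian surface. Let $\phi_j$ be eigenfunctions of frequencies $\lambda_j\to\infty$ with a quantum limit $\mu$. Assume that $\supp\mu$ contains two linearly independent vectors over one point of $\X$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $p\in(4,\infty]$,
\[
\liminf_{j\to\infty}\ \lambda_j^{-2}\,\|\phi_j\|_p^{4p/(p-4)}\,\N(\phi_j)>0 .
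\]
\item If $\X$ has no conjugate points, then
\[
\liminf_{j\to\infty}\ \lambda_j^{-1}\,\N(\phi_j)>0 .
\]
\end{enumerate}
\end{thm}

\begin{proof}
It suffices to show that every subsequence has a further subsequence along which the quantity in question is bounded below. We may therefore work in the setting fixed at the beginning of this section.

Let $\eps>0$, and let $M$ be as in the corresponding case of Proposition~\ref{prop:large}. Split the pairing of Proposition~\ref{prop:crossing} according to the size of $E$. For large $j$, the Cauchy-Schwarz inequality and Proposition~\ref{prop:dirichlet} give
\begin{align*}
\frac{c_0}2\le|(hYE,v_0v_1)|
&\le C\,\|h\nabla E\|_{L^2(\{E\le M\})}\,\|v_0v_1\|_2+C\,\|h\nabla E\|_2\,\|v_0v_1\|_{L^2(\{E>M\})}\\
&\le C\,\|h\nabla E\|_{L^2(\{E\le M\})}+C\sqrt\eps ,
\end{align*}
where $C$ does not depend on $\eps$. Fix $\eps$ so small that $C\sqrt\eps\le c_0/4$. Then
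\[
\int_{\{E\le M\}}|\nabla E|^2\ge c\lambda^2 .
\]
By Proposition~\ref{prop:euler}, this implies $\N(\phi)\ge c'\lambda^2/M^2$ for large $j$. Substituting the two values of $M$ yields (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If no such constant exists, there are eigenfunctions $\phi_j$ with $\N(\phi_j)/\lambda_j\to0$. Since $\N(\phi_j)\ge1$, the frequencies tend to infinity. Along a subsequence there is a quantum limit, and its support is all of $S\X$ by Proposition~\ref{prop:DJN}. A negatively curved surface has no conjugate points, so this contradicts Theorem~\ref{thm:precise}(ii). The same argument, with part (i) in place of part (ii), proves \eqref{eq:Lp}.
\end{proof}

\end{document}
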